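\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbb D}
\newcommand{\vep}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Curvature and uniformization of K\"ahler-Einstein metrics with log canonical singularities}
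\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $L^2$ norm of the curvature of the K\"ahler-Einstein metric on a projective log canonical pair with standard coefficients by Chern numbers, with the constants of the smooth case. As an application, we prove in every dimension that equality in the Miyaoka-Yau inequality characterizes the Baily-Borel compactifications of ball quotients among such pairs. We obtain a corresponding characterization for every bounded symmetric domain. We also show that any complete K\"ahler-Einstein metric near an isolated log canonical singularity has square integrable curvature.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Aubin and Yau \cite{A,Y1}, a compact complex manifold with ample canonical bundle carries a K\"ahler-Einstein metric. The Chern-Weil formula expresses the $L^2$ norm of its curvature by two Chern numbers. From this Yau \cite{Y0} deduced the Miyaoka-Yau inequality and showed that equality holds exactly for quotients of the ball. The metric has since been constructed on varieties with Kawamata log terminal (klt) singularities \cite{EGZ} and with log canonical singularities \cite{BG}. Datar-Fu-Song \cite{DFS} constructed and compared such metrics near an isolated log canonical singularity, and Fu-Song \cite{FS} recently proved that the non-klt locus is at infinite distance.

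Much less is known about the curvature. In dimension two, R.~Kobayashi \cite{Kob,Kob2} found locally symmetric model metrics for the log canonical singularities and used them to extend Yau's theorem to singular surfaces. The results on surfaces in \cite{DFS} rest on the same models. In higher dimension there is no list of models and the curvature is in general unbounded, so the stability theorem \cite[Theorem 1.4]{DFS} has to assume bounded geometry. In this paper we prove a curvature estimate that needs no model, and we use it to extend Kobayashi's uniformization theorem to all dimensions.

Let $X$ be a normal projective variety of dimension $n\ge2$, and let
$$\Delta=\sum_i\Big(1-\frac1{m_i}\Big)\Delta_i,\qquad m_i\in\{2,3,\dots,\infty\}.$$
We call $(X,\Delta)$ a \emph{stable pair} if it is log canonical and $\cL=K_X+\Delta$ is ample. The case $\Delta=0$ is allowed. Let $\Sigma$ be the non-klt locus and let $X^\circ=X_{reg}\setminus\mathrm{Supp}\,\Delta$. We denote by $\omega$ the K\"ahler-Einstein metric of \cite{BG}, so that $\Ric(\omega)=-\omega$ on $X^\circ$, and by $R$ its curvature tensor. We write $|R|^2=\sum|R_{i\bar jk\bar l}|^2$ in a unitary frame. The orbifold Chern number $\hat c_2\cdot\cL^{n-2}$ of the pair is recalled in Section \ref{setup}. When $n=2$, it is the orbifold Euler number of $X\setminus\Sigma$.

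\begin{theorem}\label{energy}
For every stable pair $(X,\Delta)$,
\begin{equation}\label{main}
\int_{X^\circ}|R|^2\,\omega^n\le(2\pi)^n\Big(2n(n-1)\,\hat c_2\cdot\cL^{n-2}-n(n-2)\,\cL^n\Big).
\end{equation}
\end{theorem}

When $X$ is smooth and $\Delta=0$, the two sides of \eqref{main} are equal. Since $|R|^2\ge\frac{2n}{n+1}$, Theorem \ref{energy} contains the Miyaoka-Yau inequality $2(n+1)\hat c_2\cdot\cL^{n-2}\ge n\cL^n$, which is due to Guenancia-Taji \cite{GT} in this generality. Our main application settles the case of equality.

Let $\bD$ be a bounded symmetric domain and $\Gamma\subset\Aut(\bD)$ a lattice, possibly with torsion. The Baily-Borel compactification of the orbifold $\Gamma\backslash\bD$ is naturally a stable pair $(X_\Gamma,\Delta_\Gamma)$, see Section \ref{BB}.

\begin{theorem}\label{ball}
A stable pair $(X,\Delta)$ satisfies
$$2(n+1)\,\hat c_2\cdot\cL^{n-2}=n\,\cL^n$$
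if and only if it is isomorphic to $(X_\Gamma,\Delta_\Gamma)$ for a lattice $\Gamma\subset\Aut(\mathbb B^n)$.
\end{theorem}

Nothing is assumed about the singularities beyond log canonicity. It is part of the conclusion that $X\setminus\Sigma$ is an orbifold and that $\Sigma$ is a finite set of complex hyperbolic cusps, near which the results of \cite{DFS,FHJ} apply.

Theorem \ref{ball} is a special case of a statement for all bounded symmetric domains. Give $\bD$ its invariant metric with $\Ric=-\omega$. After raising two indices, its curvature is an element $R_\bD\in\End(\mathbb C^n\otimes\mathbb C^n)$. Let $\gamma(\bD)$ be the ratio $c_2c_1^{n-2}/c_1^n$ for the compact dual of $\bD$. We call an algebraic tensor field on $X^\circ$ \emph{logarithmic} if, at the general point of each $\Delta_i$, it extends to the orbifold chart when $m_i<\infty$, and to the corresponding tensor product of $T(-\log\Delta_i)$ and its dual when $m_i=\infty$. If $\Delta=0$, this is just a holomorphic tensor field on $X_{reg}$.

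\begin{theorem}\label{symm}
Let $\bD$ be a bounded symmetric domain of dimension $n$. A stable pair $(X,\Delta)$ is isomorphic to $(X_\Gamma,\Delta_\Gamma)$ for a lattice $\Gamma\subset\Aut(\bD)$ if and only if the following two conditions hold.
\begin{enumerate}
\item There is a logarithmic section $\sigma$ of $\End(T\otimes T)$ which is linearly equivalent to $R_\bD$ at one point of $X^\circ$.
\item $\hat c_2\cdot\cL^{n-2}=\gamma(\bD)\,\cL^n$.
\end{enumerate}
Moreover, condition \textnormal{(1)} alone implies
\begin{equation}\label{defect}
\int_{X^\circ}|R-\sigma|^2\,\omega^n\le2n(n-1)(2\pi)^n\Big(\hat c_2\cdot\cL^{n-2}-\gamma(\bD)\cL^n\Big).
\end{equation}
\end{theorem}

Both conditions are algebraic. This gives a uniform proof of the following statement, which for arithmetic lattices is due to Kazhdan \cite{Kaz}.

\begin{corollary}\label{conj}
For any lattice $\Gamma\subset\Aut(\bD)$, $\dim\bD\ge2$, and any field automorphism $\tau$ of $\mathbb C$, the conjugate pair $(X_\Gamma^\tau,\Delta_\Gamma^\tau)$ is the Baily-Borel compactification of a quotient of the same domain $\bD$.
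\end{corollary}

The method also applies in the local setting of \cite{DFS}.

\begin{theorem}\label{local}
Let $(\cU,p)$ be a germ of an isolated log canonical (non-klt) algebraic singularity of dimension $n\ge2$. Let $\omega$ be a K\"ahler metric on $\cU\setminus\{p\}$ with $\Ric(\omega)=-\omega$, which is either complete near $p$ or one of the metrics of \cite[Theorem 1.1]{DFS}. Then $\int|R|^2\omega^n$ is finite on a punctured neighborhood of $p$.
\end{theorem}

\begin{remark}
Theorem \ref{ball} is due to Kobayashi and Kobayashi-Nakamura-Sakai \cite{Kob,Kob2,KNS} when $n=2$. When $\Sigma=\emptyset$, it is due to Greb-Kebekus-Peternell-Taji \cite{GKPT1,GKPT2} and Claudon-Graf-Guenancia \cite{CGG}. Log smooth pairs were treated under additional assumptions by Tian-Yau \cite{TY}, Tsuji \cite{Ts} and Deng \cite{De}, and Cadorel \cite{Ca} considered log canonical varieties with hypotheses on the singularities. For other domains, see \cite{Si,Y2,VZ} in the smooth and log smooth cases and \cite{GP} for klt pairs. The use of a tensor of curvature type comes from Catanese-Di Scala \cite{CD}. The proofs in \cite{GKPT1,GKPT2,CGG} restrict a Higgs sheaf to a surface and do not estimate the curvature of the K\"ahler-Einstein metric. We do not know of an earlier proof of \eqref{main} for general klt varieties.
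\end{remark}

\begin{remark}
We do not prove that \eqref{main} is always an equality. Theorem \ref{local} is an integral bound, and it does not remove the bounded geometry assumption from the pointwise stability theorem of \cite{DFS}. The preprint \cite{FS} is used in Theorems \ref{ball}--\ref{local} through Theorem \ref{known}(3) below.
\end{remark}

The difficulty in Theorem \ref{energy} is the following. For a smooth approximation $\omega_j$ of $\omega$, the Chern-Weil formula contains the $L^2$ norm of $\Ric(\omega_j)+\omega_j$. For the natural approximations this error is only small in $L^1$, as was observed and exploited in \cite{Gu,GT,CCHSTT}. We show that $L^1$ is enough (Proposition \ref{semicont}). We keep $\omega_j$ as the base metric and run Simpson's heat flow \cite{Si} on the Higgs bundle $T\oplus\mathcal O$ until the mean curvature is uniformly small. The main point is that this flow does not change the limit of the bundle metrics, however long it runs. No Sobolev inequality, non-collapsing or stability is needed.

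The paper is organized as follows. Section 2 constructs the approximations, and Section 3 proves Theorem \ref{energy}. In Section 4 we show that a stable pair with locally symmetric K\"ahler-Einstein metric is a Baily-Borel compactification. Theorems \ref{ball} and \ref{symm} are proved in Section 5, and Theorem \ref{local} in Section 6.

\section{Approximation of the K\"ahler-Einstein metric}

\subsection{The set-up.}\label{setup}
We write $\omega=\sqrt{-1}\sum g_{i\bar j}dz^i\wedge d\bar z^j$ and $\Box=\tr_\omega\ddbar$, and we put $\Ric(\mu)=-\ddbar\log\mu$ for a volume form $\mu$. Norms of tensors are Hilbert-Schmidt norms in a unitary frame.

An orbifold is a smooth Deligne-Mumford stack with trivial generic stabilizer. It is projective if its coarse space is, and then every ample class contains an orbifold K\"ahler form. We use the Aubin-Yau theorem and the long time existence of Simpson's flow on compact orbifolds. Their proofs consist of local estimates and the maximum principle, and apply without change.

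Fix a K\"ahler form $\omega_X\in2\pi c_1(\cL)$. Let $\mu_X$ be the adapted measure of $(X,\Delta)$ with $\Ric(\mu_X)=-\omega_X$ on $X^\circ$. We use the following known results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item \cite{BG} On $X^\circ$ we have $\omega=\omega_X+\ddbar\varphi_{KE}$ and $\omega^n=e^{\varphi_{KE}}\mu_X$, where $\varphi_{KE}$ is smooth and bounded above. Moreover $\int_{X^\circ}\omega^n=(2\pi)^n\cL^n$.
\item \cite{So,DGG} \textnormal{(see also \cite[Proposition 3.4]{FS})} If $f_1,\dots,f_l$ generate the ideal of $\Sigma$ near a point, then $\varphi_{KE}\ge\delta\log\sum|f_i|^2-C_\delta$ near that point for every $\delta>0$.
\item \cite[Theorem 1.1 and Proposition 3.4]{FS} On each compact subset of $X\setminus\Sigma$ we have $\omega\ge c\,\omega_X$ for some $c>0$. The distance in $(X^\circ,\omega)$ from a fixed point to $x$ tends to infinity as $x\to\Sigma$.
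\end{enumerate}
\end{theorem}

\begin{definition}\label{model}
A model of $(X,\Delta)$ is a projective orbifold $\cY$ with a birational morphism $\pi:\cY\to X$ and a reduced divisor $\cD$, such that:
\begin{enumerate}
\item[(a)] the components of $\cD$ and the exceptional divisors form a simple normal crossing divisor;
\item[(b)] over the complement of a closed set $Z\subset X$ of codimension at least $3$, we have $K_\cY+\cD=\pi^*\cL$, the support of $\cD$ is $\pi^{-1}(\Sigma)$, and $X\setminus\Sigma$ is the coarse space of $\cY\setminus\cD$.
\end{enumerate}
We put $\hat c_2\cdot\cL^{n-2}=c_2(\Omega^1_\cY(\log\cD))\cdot(\pi^*\cL)^{n-2}$.
\end{definition}

By (b), the isotropy group along $\Delta_i$ has order $m_i$ if $m_i<\infty$. The next lemma is standard, and its proof shows that our number is the orbifold Chern number of a dlt modification, as in \cite{GT}. The compactification step follows an argument of C.~Xu in \cite{LT}.

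\begin{lemma}\label{exist}
Models exist, and $\hat c_2\cdot\cL^{n-2}$ does not depend on the model. Also $c_1(\Omega^1_\cY(\log\cD))^2\cdot(\pi^*\cL)^{n-2}=\cL^n$.
\end{lemma}

\begin{proof}
Let $(X',\Delta')\to(X,\Delta)$ be a dlt modification \cite[\S1.4]{Ko}. It is crepant and its exceptional divisors have coefficient $1$. A dlt pair with standard coefficients is an orbifold in codimension two. Thus outside a closed set $Z'$ of codimension at least $3$, $X'$ is the coarse space of an orbifold $\mathcal X'$ on which $\lfloor\Delta'\rfloor$ becomes a simple normal crossing divisor $\cD'$, and $K_{\mathcal X'}+\cD'$ is the pullback of $\cL$.

By \cite[Theorems 4.4 and 5.3]{Kr}, $\mathcal X'$ is a locally closed substack of a proper stack $\mathcal P$ with projective coarse space. Take the closure of $\mathcal X'$ in $\mathcal P\times X'$ and apply functorial resolution of singularities, without changing $\mathcal X'$. This gives $\cY$ satisfying (a), with $\cD$ the closure of $\cD'$. Condition (b) holds if $Z$ is the union of the images of $Z'$ and of the non-divisorial components of the exceptional locus of $X'\to X$.

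Now take any model, and let $S$ be the intersection of $n-2$ general members of $|k\cL|$. It misses $Z$, which gives the formula for $c_1^2$. On the orbifold surface $\mathcal S=\pi^{-1}(S)$ there is an exact sequence
$$0\to\mathcal O(-k\pi^*\cL)^{\oplus(n-2)}\to\Omega^1_\cY(\log\cD)|_{\mathcal S}\to\Omega^1_{\mathcal S}(\log\cD)\to0.$$
By the Gauss-Bonnet formula, $c_2$ of the last term is the orbifold Euler number of $S\setminus\Sigma$. This number, together with $k$ and $\cL^n$, therefore determines $\hat c_2\cdot\cL^{n-2}$.
\end{proof}

\subsection{The perturbed equations.}\label{perturbed}
We work in a setting that will also cover Section 6. Let $\cY$ be a compact K\"ahler orbifold with the following data.
\begin{itemize}
\item A simple normal crossing divisor $\sum\cE_k$, with defining sections $s_k$ and hermitian metrics of curvature $\Theta_k$, such that $t_k=-\log|s_k|^2\ge1$.
\item A measure $\mu=\prod|s_k|^{2a_k}dV$, where $dV$ is a smooth volume form and $a_k\ge-1$.
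\item A smooth closed form $\theta\ge0$, and an effective $\mathbb Q$-divisor $B$ whose support contains every $\cE_k$, such that $[\theta]-2\pi c_1(B)$ contains a K\"ahler form $\eta$.
\end{itemize}
Let $U=\cY\setminus\mathrm{Supp}\,B$. There is a function $\psi=\log|s_B|^2\le-c\sum t_k$ with $\theta+\ddbar\psi=\eta$ on $U$. The form $\xi=\theta+\Ric(\mu)$ extends smoothly to $\cY$. We call a smooth function $\varphi$ on $U$ \emph{admissible} if
$$\delta\psi-C_\delta\le\varphi\le C\qquad\text{for every }\delta>0.$$

For $0<\vep\le1$, the Aubin-Yau theorem gives a K\"ahler metric $\omega_\vep=\theta+\vep\eta+\ddbar\varphi_\vep$ on $\cY$ with
\begin{equation}\label{MA}
\omega_\vep^n=e^{\varphi_\vep}\prod_k(|s_k|^2+\vep)^{a_k}dV.
\end{equation}
Its Ricci form is
\begin{equation}\label{ricci}
\Ric(\omega_\vep)=-\omega_\vep+\xi+\vep\eta-\sum_ka_k\theta_{k,\vep},
\end{equation}
where
\begin{equation}\label{thetak}
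\theta_{k,\vep}=\Theta_k+\ddbar\log(|s_k|^2+\vep)=\frac{\vep\sqrt{-1}\,\nabla s_k\wedge\overline{\nabla s_k}}{(|s_k|^2+\vep)^2}+\frac{\vep\,\Theta_k}{|s_k|^2+\vep}.
\end{equation}
The convergence below is proved along the lines of \cite[Section 2]{DFS}, and the $L^1$ bound follows \cite{Gu}.

\begin{proposition}\label{approx}
There is a unique admissible $\varphi$ with $\omega=\theta+\ddbar\varphi>0$ and $\omega^n=e^\varphi\mu$ on $U$. As $\vep\to0$, we have $\varphi_\vep\to\varphi$ in $C^\infty_{loc}(U)$, and
\begin{equation}\label{L1}
\int_\cY|\vep\eta|_{\omega_\vep}\omega_\vep^n\to0,\qquad\limsup_{\vep\to0}\int_\cY|\theta_{k,\vep}|_{\omega_\vep}\omega_\vep^n\le2\pi n\,\cE_k\cdot[\theta]^{n-1}.
\end{equation}
\end{proposition}

\begin{proof}
All constants are independent of $\vep$. Put $|s|^2=\prod|s_k|^2$. Since $a_k\ge-1$, we have $\prod(|s_k|^2+\vep)^{a_k}\le C|s|^{-2}$.

\smallskip\noindent{\bf Step 1: The $C^0$ estimate.}
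The total mass in \eqref{MA} is bounded, so the mean of $\varphi_\vep$ on a fixed small ball in $U$ is bounded above. As $\ddbar\varphi_\vep\ge-C\eta$, this gives $\varphi_\vep\le C$.

For $0<\delta<1$, let $u=\delta\psi-\kappa\sum\log t_k$. If $\kappa>0$ is small in terms of $\delta$, then
$$\theta+\ddbar u\ge\frac\delta2\eta+\kappa\sum_k\frac{\sqrt{-1}\partial t_k\wedge\dbar t_k}{t_k^2},\qquad\text{hence}\qquad(\theta+\ddbar u)^n\ge\frac{c_\delta\,dV}{|s|^2\prod t_k^2}.$$
The minimum of $\varphi_\vep-u$ is attained in $U$, and there \eqref{MA} gives $e^{\varphi_\vep}\ge c_\delta\prod t_k^{-2}$. At that point
$$\varphi_\vep-u\ge-\delta\psi-2\sum\log t_k-C_\delta\ge-C_\delta'.$$
Therefore $\varphi_\vep\ge u-C_\delta'\ge2\delta\psi-C_\delta''$ everywhere.

\smallskip\noindent{\bf Step 2: The second order estimate.}
By \eqref{ricci} and \eqref{thetak}, $\Ric(\omega_\vep)\le C|s|^{-2}\eta$. Let $w=\log\tr_\eta\omega_\vep+A(\psi-\varphi_\vep)$. For large $A$, the Aubin-Yau inequality gives
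$$\Box_{\omega_\vep}w\ge\tr_{\omega_\vep}\eta-An-\frac{C|s|^{-2}}{\tr_\eta\omega_\vep}.$$
The maximum of $w$ is attained in $U$. There, either $\tr_\eta\omega_\vep\le|s|^{-2}$ or $\tr_{\omega_\vep}\eta\le An+C$. In both cases \eqref{MA} gives $\tr_\eta\omega_\vep\le C_A|s|^{-2}$. By Step 1,
$$\max w\le C_A+\sup\Big(-\log|s|^2+\frac A2\psi\Big),$$
and this is finite for large $A$. So $\omega_\vep$ is uniformly equivalent to $\eta$ on compact subsets of $U$. By the Evans-Krylov and Schauder estimates, every sequence $\vep\to0$ has a subsequence along which $\varphi_\vep$ converges smoothly on $U$ to an admissible solution.

\smallskip\noindent{\bf Step 3: Uniqueness.}
Let $\varphi,\varphi'$ be admissible solutions, with metrics $\omega,\omega'$. The function $(1-\delta)\varphi'+\delta\psi-\varphi$ attains its maximum in $U$. There $(1-\delta)\omega'\le\omega$, so $\varphi'-\varphi\le-n\log(1-\delta)$. Since $\psi-\varphi'\le C$, the maximum is $O(\delta)$. Letting $\delta\to0$ gives $\varphi'\le\varphi$, and equality follows by symmetry.

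\smallskip\noindent{\bf Step 4: The $L^1$ estimate.}
The first limit in \eqref{L1} holds because $\int\eta\wedge\omega_\vep^{n-1}$ is bounded. For the second, we first show that this measure does not concentrate on $B$.

Fix $\delta\in(0,1)$ and $T_0$. By Step 1 we can choose $A$, and then $T>T_0$, so that for all $\vep$
$$\delta\psi+A>\varphi_\vep+1\ \text{ on }\{\psi\ge-T_0\},\qquad\delta\psi+A<\varphi_\vep-1\ \text{ on }\{\psi\le-T\}.$$
The regularized maximum of $\varphi_\vep$ and $\delta\psi+A$ is smooth and $(\theta+\vep\eta)$-PSH on $\cY$. Since $\theta+\delta\ddbar\psi\ge(1-\delta)\theta$, Stokes' theorem gives
$$\int_{\{\psi<-T\}}\eta\wedge\omega_\vep^{n-1}\le\int_\cY\eta\wedge(\theta+\vep\eta)^{n-1}-(1-\delta)^{n-1}\int_{\{\psi>-T_0\}}\eta\wedge\theta^{n-1}.$$
The right side is as small as we like if $\vep$, $\delta$ and $1/T_0$ are small.

The functions $\chi_\vep=\vep/(|s_k|^2+\vep)$ are at most $1$ and tend to $0$ uniformly on $\{\psi\ge-T\}$. Hence $\int\chi_\vep\,\eta\wedge\omega_\vep^{n-1}\to0$. By \eqref{thetak} we have $\theta_{k,\vep}\ge-C\chi_\vep\eta$, and so
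$$|\theta_{k,\vep}|_{\omega_\vep}\le\tr_{\omega_\vep}\theta_{k,\vep}+2C\chi_\vep\tr_{\omega_\vep}\eta.$$
Integrating and using $[\theta_{k,\vep}]=2\pi c_1(\cE_k)$ proves \eqref{L1}.
\end{proof}

\subsection{Application to stable pairs.}\label{application}
Fix a model $(\cY,\cD,\pi)$. The divisor $\pi^*\cL$ is big, and its augmented base locus is the exceptional locus. So there is an effective $\mathbb Q$-divisor $B$ with $\pi^*\cL-B$ ample, whose support contains $\cD$ and the exceptional divisors but none of the $\Delta_i$ with $m_i<\infty$.

For $m\ge1$, let $\cY_m\to\cY$ be the orbifold obtained by taking the $m$-th root of each component $\cD_k$ of $\cD$. All the $\cY_m$ contain $U=\cY\setminus\mathrm{Supp}\,B$. The residue sequence gives
\begin{equation}\label{chern}
c(\Omega^1_{\cY_m})=c(\Omega^1_\cY(\log\cD))\prod_k\Big(1-\frac{\cD_k}m\Big).
\end{equation}
Let the $\cE_k\subset\cY_m$ be the reduced preimages of the components of $\cD$ and of the exceptional divisors. Then $K_{\cY_m}=\pi^*\cL+\sum a_k\cE_k$ with $a_k\ge-1$, because $(X,\Delta)$ is log canonical. We have
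\begin{equation}\label{degree}
\begin{cases}
\cE_k\cdot(\pi^*\cL)^{n-1}=0&\text{if $\cE_k$ is exceptional over $X$,}\\
\cE_k\cdot(\pi^*\cL)^{n-1}\le C/m\ \text{ and }\ a_k=-1&\text{otherwise,}
\end{cases}
\end{equation}
where $C$ is independent of $m$.

Apply Proposition \ref{approx} on $\cY_m$ with $\theta=\pi^*\omega_X$ and $\mu=\pi^*\mu_X$, so that $\xi=0$. Call the resulting metrics $\omega_{m,\vep}$. Add to $B$ a small multiple of a divisor containing $\pi^{-1}(X\setminus X^\circ)$. For the enlarged divisor, both $\lim_{\vep\to0}\varphi_\vep$ and $\pi^*\varphi_{KE}$ are admissible solutions, by Theorem \ref{known}(1) and (2). So they agree. With \eqref{ricci}, \eqref{L1} and \eqref{degree}, this proves the following.

\begin{corollary}\label{sequence}
The metric $\omega$ is a smooth orbifold metric on $U$, and in particular at the general point of each $\Delta_i$ with $m_i<\infty$. For each $m$, we have $\omega_{m,\vep}\to\omega$ in $C^\infty_{loc}(U)$ as $\vep\to0$, and
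$$\limsup_{\vep\to0}\int_{\cY_m}|\Ric(\omega_{m,\vep})+\omega_{m,\vep}|\,\omega_{m,\vep}^n\le\frac Cm$$
with $C$ independent of $m$.
\end{corollary}

\section{The curvature estimate}

For a K\"ahler metric, put
$$R^\circ_{i\bar jk\bar l}=R_{i\bar jk\bar l}+\frac{g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j}}{n+1}.$$
If $\Ric(\omega)=-\omega$, then $|R^\circ|^2=|R|^2-\frac{2n}{n+1}$. The goal of this section is the following semicontinuity statement.

\begin{proposition}\label{semicont}
Let $(\cY_j,\omega_j)$ be compact connected K\"ahler orbifolds with volumes bounded below by a positive constant, all containing a manifold $U$ as an open subset. Suppose that $\omega_j$ converges in $C^\infty_{loc}(U)$ to a K\"ahler metric $\omega$, and that
$$\int_{\cY_j}|\Ric(\omega_j)+\omega_j|\,\omega_j^n\to0.$$
Then
$$\int_U|R^\circ(\omega)|^2\omega^n\le\frac{4\pi^2n(n-1)}{n+1}\,\liminf_{j\to\infty}\big(2(n+1)c_2(\cY_j)-nc_1(\cY_j)^2\big)\cdot[\omega_j]^{n-2}.$$
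\end{proposition}

\subsection{The Higgs bundle.}
We recall the construction of \cite{Si}. On a K\"ahler orbifold $(W,\omega)$, let $V=T_W\oplus\mathcal O$. Let $\Phi=\sum\Phi_kdz^k$ be the Higgs field which vanishes on $T_W$ and satisfies $\Phi_k(1)=(n+1)^{-1/2}\partial/\partial z^k$.

For a hermitian metric $h$ on $V$, let $G_h=\sum G_{k\bar l}\,dz^k\wedge d\bar z^l$ be the trace-free part of $F_h+[\Phi,\Phi^{*h}]$, and let $\cK_h=\sqrt{-1}\Lambda_\omega G_h$. Their norms are taken with respect to $h$ and $\omega$. If $W$ is compact, the Chern-Weil formula for the Hitchin-Simpson connection \cite[Proposition 3.4]{Si} gives
\begin{equation}\label{CW}
\int_W\big(|G_h|^2-|\cK_h|^2\big)\omega^n\le\frac{4\pi^2n(n-1)}{n+1}\big(2(n+1)c_2(W)-nc_1(W)^2\big)\cdot[\omega]^{n-2}.
\end{equation}
The difference of the two sides is a positive multiple of $\int|\partial_h\Phi|^2\omega^n$.

Let $g$ be the metric on $V$ given by $\omega$ on $T_W$ and by $1$ on $\mathcal O$. Take a unitary frame $e_0=1,e_1,\dots,e_n$, and let $E_{kl}$ be the matrix unit sending $e_l$ to $e_k$. Then $\Phi_k=(n+1)^{-1/2}E_{k0}$ and $[\Phi_k,\Phi_l^*]=(E_{kl}-\delta_{kl}E_{00})/(n+1)$. Hence
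$$(G_g)_{k\bar l}=\sum_{i,j=1}^nR^\circ_{i\bar jk\bar l}E_{ji}-\frac{(\Ric+\omega)_{k\bar l}}{n+1}\,\Id.$$
It follows that
\begin{equation}\label{Kg}
|\cK_g|\le|\Ric(\omega)+\omega|,\qquad\text{and}\qquad|G_g|^2=|R^\circ|^2\ \text{ when }\Ric(\omega)=-\omega.
\end{equation}
The $\Phi_k$ and their adjoints generate the full matrix algebra. So a self-adjoint endomorphism that commutes with $\Phi$ is scalar. By finite dimensionality, every self-adjoint $P$ with $\tr P=1$ satisfies the pointwise inequality
\begin{equation}\label{schur}
\Big|P-\frac{\Id}{n+1}\Big|\le C(n)\,\big|[\Phi,P]\big|.
\end{equation}

\subsection{Comparison of two bundle metrics.}
The next lemma replaces the global $C^0$ estimate that one would usually need. We allow a boundary for use in Section 6.

\begin{lemma}\label{compare}
Let $(W_j,\omega_j)$ be compact K\"ahler orbifolds, possibly with boundary, whose interiors contain a manifold $U$ as an open subset. Suppose $\omega_j\to\omega$ in $C^\infty_{loc}(U)$, where $\Ric(\omega)=-\omega$. Let $g_j$ be the induced metric on $V$. Let $h_j=g_j(H_j\cdot,\cdot)$ be another metric, with $\det H_j=1$, and with $H_j=\Id$ on $\partial W_j$. Assume that
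$$\int_{W_j}\big(|\cK_{g_j}|+|\cK_{h_j}|\big)\omega_j^n\to0,\qquad\sup_{W_j}|\cK_{h_j}|\to0.$$
Then $H_j\to\Id$ locally uniformly on $U$ and in $W^{1,2}_{loc}(U)$. For every open set $U'\subset U$,
\begin{equation}\label{lsc}
\int_{U'}|R^\circ(\omega)|^2\omega^n\le\liminf_{j\to\infty}\int_{U'}|G_{h_j}|^2\omega_j^n.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$ where possible. Let $D''=\dbar+[\Phi,\cdot]$. Taking the trace in \cite[Lemma 3.1]{Si} gives
$$\Box\,\tr H=\tr\big(H(\cK_g-\cK_h)\big)+\big|(D''H)H^{-1/2}\big|_g^2.$$
Put
$$f=\log\frac{\tr H}{n+1},\qquad P=\frac H{\tr H}.$$
Since $\det H=1$, we have $f\ge0$. Using $\tr(\dbar H)=(\tr H)\dbar f$ to complete the square, we obtain
\begin{equation}\label{boxf}
\Box f=\tr\big(P(\cK_g-\cK_h)\big)+Q,\qquad Q=\frac{\big|(D''H-H\dbar f)H^{-1/2}\big|_g^2}{\tr H}.
\end{equation}
Now $D''P=(D''H-H\dbar f)/\tr H$, and the eigenvalues of $H$ are at most $\tr H$. Hence
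$$Q\ge|D''P|^2=|\dbar P|^2+|[\Phi,P]|^2.$$
The endomorphism $P$ is positive of trace one, and it is self-adjoint for both $g$ and $h$. So the first term in \eqref{boxf} is at most $|\cK_g|+|\cK_h|$ in absolute value.

We have $\int\Box f\,\omega_j^n\le0$, because $f\ge0$ and $f=0$ on the boundary. Integrating \eqref{boxf} therefore gives
\begin{equation}\label{small}
\int_{W_j}\big(|\dbar P|^2+|[\Phi,P]|^2\big)\omega_j^n\to0,\qquad\int_{W_j}|\Box f|\,\omega_j^n\to0.
\end{equation}
By \eqref{schur}, $P\to\Id/(n+1)$ in $L^2$. Since $f=-\frac1{n+1}\log\det((n+1)P)$, it follows that $f\to0$ in measure on compact subsets of $U$.

We next improve this to uniform convergence. On a coordinate ball $\mathbb B\Subset U$, write $f=p+q$, where $\Box p=0$ and $q|_{\partial\mathbb B}=0$. The metrics $\omega_j$ converge smoothly on $\overline{\mathbb B}$, so elliptic estimates there are uniform. By \eqref{small}, $q\to0$ in $L^1(\mathbb B)$, and hence $p\to0$ in measure. But $p\ge0$, since $f\ge0$ on $\partial\mathbb B$. Harnack's inequality now gives $p\to0$ locally uniformly. On $\mathbb B$, both $\cK_g$ and $\cK_h$ tend to zero uniformly, so $\Box q=\Box f\ge-o(1)$ by \eqref{boxf}. The maximum principle gives $q\le o(1)$. Thus $0\le f\le p+o(1)$, and $f\to0$ locally uniformly.

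As $\det H=1$, this means that $H\to\Id$ locally uniformly. Since $P$ is self-adjoint, \eqref{small} controls its full covariant derivative. From $H=(\det P)^{-1/(n+1)}P$ we get $H\to\Id$ in $W^{1,2}_{loc}$.

Finally,
$$G_h=G_g+\dbar(H^{-1}\partial_gH)+[\Phi,H^{-1}\Phi^{*g}H-\Phi^{*g}].$$
So $G_{h_j}$ converges as a distribution on $U$ to the tensor $G_g$ of the limit metric $\omega$. The norms defined by $(h_j,\omega_j)$ converge locally uniformly to the limit norm. Weak lower semicontinuity of the $L^2$ norm and \eqref{Kg} give \eqref{lsc}.
\end{proof}

\subsection{Proof of Theorem \ref{energy}.}

\begin{proof}[Proof of Proposition \ref{semicont}]
Note that $\Ric(\omega)=-\omega$ on $U$. Let $e_j=\int|\cK_{g_j}|\omega_j^n$ and $v_j=\int\omega_j^n$. By \eqref{Kg}, $e_j\to0$.

For fixed $j$, run the flow
\begin{equation}\label{flow}
h^{-1}\partial_th=-\cK_h,\qquad h(0)=g_j,
\end{equation}
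with the base metric $\omega_j$ held fixed. By \cite[Section 6]{Si}, the flow exists for all time and preserves $\det h$, and $(\partial_t-\Box)|\cK_h|\le0$ weakly. Hence $|\cK_{h(t)}|\le e^{t\Box}|\cK_{g_j}|$. As $t\to\infty$, the right side converges uniformly to the mean value $e_j/v_j$. So at a sufficiently large time, depending on $j$, we obtain a metric $h_j$ with
$$\sup|\cK_{h_j}|\le2e_j/v_j.$$
As $v_j\ge c>0$, the $L^1$, $L^2$ and $L^\infty$ norms of $\cK_{h_j}$ all tend to zero. Apply \eqref{CW} to $h_j$, and conclude by Lemma \ref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
In Corollary \ref{sequence}, choose $\vep_m\to0$ fast enough. Then the metrics $\omega_{m,\vep_m}$ satisfy the hypotheses of Proposition \ref{semicont} on the manifold locus of $U$. By \eqref{chern} and Lemma \ref{exist}, we may also arrange that the Chern numbers in that proposition converge to $(2\pi)^{n-2}\big(2(n+1)\hat c_2\cdot\cL^{n-2}-n\cL^n\big)$. Thus
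$$\int_{X^\circ}|R^\circ|^2\omega^n\le(2\pi)^n\,\frac{n(n-1)}{n+1}\big(2(n+1)\hat c_2\cdot\cL^{n-2}-n\cL^n\big).$$
Adding $\frac{2n}{n+1}\int\omega^n=\frac{2n}{n+1}(2\pi)^n\cL^n$ to both sides gives \eqref{main}.
\end{proof}

\section{Locally symmetric K\"ahler-Einstein metrics}

\subsection{Baily-Borel compactifications.}\label{BB}
We recall some standard facts. Let $\Gamma\subset\Aut(\bD)$ be a lattice. By Margulis' arithmeticity theorem, $\Gamma$ has a torsion free normal subgroup $\Gamma'$ of finite index which is a product of arithmetic lattices and of lattices acting on balls.

If $\Gamma'$ is small enough, then $\Gamma'\backslash\bD$ has a normal projective Baily-Borel compactification. It is dominated by a smooth projective toroidal compactification $Y'$ with simple normal crossing boundary $D'$, and $\Gamma/\Gamma'$ acts on both \cite{BB,AMRT}. The following hold by \cite{Mu}.
\begin{itemize}
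\item $K_{Y'}+D'$ is the pullback of an ample class on the Baily-Borel compactification.
\item Holomorphic tensors on $\bD$ that are invariant under the identity component of $\Aut(\bD)$ give logarithmic tensors on $(Y',D')$.
\item The Chern numbers of $T_{Y'}(-\log D')$ are proportional to those of the compact dual.
\end{itemize}
For non-arithmetic ball quotients these facts can be found in \cite{Mok,De}.

Dividing by $\Gamma/\Gamma'$ gives a stable pair $(X_\Gamma,\Delta_\Gamma)$. The complement of its non-klt locus is $\Gamma\backslash\bD$. The boundary $\Delta_\Gamma$ consists of the branch divisors of $\bD\to\Gamma\backslash\bD$ and of the divisors at infinity, the latter with coefficient $1$. After a toroidal subdivision, the quotient orbifold $[Y'/(\Gamma/\Gamma')]$ is a model in the sense of Definition \ref{model}. In particular, $(X_\Gamma,\Delta_\Gamma)$ satisfies both conditions of Theorem \ref{symm}.

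\begin{lemma}\label{determined}
A stable pair $(X,\Delta)$ is determined by the complex space $X\setminus\Sigma$ and the restriction of $\Delta$ to it.
\end{lemma}

\begin{proof}
Let $A_k$ be the space of holomorphic sections of $\lfloor k(K_X+\Delta)\rfloor$ on $X\setminus\Sigma$, viewed as $k$-canonical forms. Let $I_k\subset A_k$ consist of the forms with $\int|s|^{2/k}<\infty$. These spaces depend only on the given data.

An element of $I_k$ has a pole of order less than $k$ along each divisor in $\Sigma$. By normality it extends to a section of $\lfloor k\cL\rfloor$ on $X$. Since the pair is log canonical, a section of a Cartier multiple $l\cL$ that vanishes on $\Sigma$ lies in $I_l$. So we can choose $0\ne s_0\in I_l$ for some $l$.

Let $k\cL$ be Cartier. We claim that $s\in A_k$ extends to $X$ if and only if $s^js_0\in I_{jk+l}$ for all $j\ge1$. If $s$ extends, then on a log resolution it has poles of order at most $k$, while $s_0$ has poles of order less than $l$. So $s^js_0$ is integrable. Conversely, if every $s^js_0$ extends to $X$, then $s$ is a meromorphic section of $k\cL$ with no polar divisor.

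The given data thus determine $\bigoplus_jH^0(X,jk\cL)$, and hence $X$. They also determine $\Delta$, since $\lfloor\Delta\rfloor$ is the divisorial part of $\Sigma$.
\end{proof}

\subsection{Extension across the singularities.}

\begin{proposition}\label{uniform}
Suppose that $(X^\circ,\omega)$ is locally holomorphically isometric to $\bD$. Then $(X,\Delta)\cong(X_\Gamma,\Delta_\Gamma)$ for a lattice $\Gamma\subset\Aut(\bD)$.
\end{proposition}

\begin{proof}
{\bf Step 1: $X\setminus\Sigma$ is an orbifold modelled on $\bD$.}
Let $x\in X\setminus\Sigma$. The local index one cover of $K_X+\Delta$ at $x$ is klt, and it is branched in codimension one exactly along the $\Delta_i$, to order $m_i$. By Braun's theorem \cite{Br}, the regular locus of a small neighborhood of a klt singularity has finite fundamental group. So there is a neighborhood $N$ of $x$ with a finite Galois cover $\rho:(N',x')\to(N,x)$, branched in the same way, such that $N'$ is normal and $N'_{reg}$ is simply connected.

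By Corollary \ref{sequence}, $\rho^*\omega$ is a smooth K\"ahler metric on the complement $N''\subset N'_{reg}$ of an analytic set of codimension at least two. By continuity it is locally isometric to $\bD$ on all of $N''$. Since $N''$ is simply connected, there is a holomorphic developing map $F:N''\to\bD$ with $F^*\omega_\bD=\rho^*\omega$.

Realize $\bD$ as the unit ball of a norm on $\mathbb C^n$. By normality $F$ extends to $N'$, and by the maximum principle the extension takes values in $\bD$. Near $x'$, Theorem \ref{known}(3) gives
$$F^*\omega_\bD\ge c\,\rho^*\omega_X.$$
On a resolution of $N'$ both sides are smooth forms, so the inequality holds everywhere there. Hence $F$ contracts no curve of $N'$ near $x'$, and it is a finite map from a neighborhood of $x'$ onto a ball.

This finite map is unramified outside a set of codimension two. The complement of such a set in a ball is simply connected, and $N'$ is irreducible at $x'$. So the map has degree one, and it is a biholomorphism by normality. Thus $N'$ is smooth at $x'$, and $\rho^*\omega$ extends there as $F^*\omega_\bD$. The Galois group acts by holomorphic isometries.

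\smallskip\noindent{\bf Step 2: The global quotient.}
Removing a proper analytic subset from a K\"ahler orbifold does not change its distance function. So Theorem \ref{known}(3) shows that the orbifold $X\setminus\Sigma$ is complete. A complete Riemannian orbifold of nonpositive curvature is developable \cite[Chapter III.$\mathcal G$]{BH}. Its universal cover is a complete simply connected manifold locally isometric to $\bD$, and so it is $\bD$.

Thus $X\setminus\Sigma=\Gamma\backslash\bD$ for a discrete group $\Gamma\subset\Aut(\bD)$, and the branch divisor is the restriction of $\Delta$. The volume is finite by Theorem \ref{known}(1), so $\Gamma$ is a lattice. Lemma \ref{determined} identifies $(X,\Delta)$ with $(X_\Gamma,\Delta_\Gamma)$.
\end{proof}

\section{The uniformization theorems}

\subsection{A Bochner principle.}
The following lemma is a log canonical analogue of the Bochner principle of \cite{GGK}.

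\begin{lemma}\label{bochner}
Every logarithmic section $\sigma$ of $\End(T\otimes T)$ is parallel on $(X^\circ,\omega)$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{application}. On $\cY_m$, $\sigma$ is a rational section of $\End(T\otimes T)$ with poles only along the $\cE_k$. Along the non-exceptional $\cE_k$ the poles have order at most $2$, since logarithmic tangent bundles are preserved by taking roots of the boundary. So $\sigma'=\sigma\prod s_k^{p_k}$ is a holomorphic section of $\End(T\otimes T)\otimes\mathcal O(\sum p_k\cE_k)$ for suitable $p_k\ge0$, where $p_k=2$ if $\cE_k$ is not exceptional.

Use $\omega_{m,\vep}$ on $T$, and the metric $|\cdot|^2/(|s_k|^2+\vep)$ on $\mathcal O(\cE_k)$, whose curvature is $\theta_{k,\vep}$. The mean curvature $\cK$ of the tensor product satisfies
$$|\cK|\le C(n)\Big(|\Ric(\omega_{m,\vep})+\omega_{m,\vep}|+\sum p_k|\theta_{k,\vep}|\Big),$$
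because the Einstein constants of $T$ and $T^*$ cancel. The Bochner formula gives
$$\Box\log(1+|\sigma'|^2)\ge\frac{|\nabla\sigma'|^2}{(1+|\sigma'|^2)^2}-|\cK|.$$
Integrate over $\cY_m$ and let $\vep\to0$. On $U$, the norm of $s_k$ in the new metric tends smoothly to $1$. By Fatou's lemma, \eqref{L1}, \eqref{degree} and Corollary \ref{sequence},
$$\int_U\frac{|\nabla\sigma|^2}{(1+|\sigma|^2)^2}\,\omega^n\le\frac Cm$$
with $C$ independent of $m$. Now let $m\to\infty$.
\end{proof}

\begin{lemma}\label{pyth}
Suppose that $\sigma$ satisfies condition \textnormal{(1)} of Theorem \ref{symm}. Then at each point of $X^\circ$ there is a unitary frame in which $\sigma=R_\bD$, and
$$|R|^2=|R_\bD|^2+|R-\sigma|^2.$$
\end{lemma}

\begin{proof}
By Lemma \ref{bochner}, $\sigma$ is equivalent to $R_\bD$ at every $x\in X^\circ$. It is fixed by the restricted holonomy group $\mathrm{Hol}$ at $x$, which is compact.

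Let $S\subset GL(n,\mathbb C)$ be the stabilizer of $R_\bD$. Since $R_\bD$ is self-adjoint on $\mathbb C^n\otimes\mathbb C^n$, the algebraic group $S$ is stable under taking adjoints. So every compact subgroup of $S$ is conjugate in $S$ to a subgroup of $S\cap U(n)$. Hence there is a $\mathrm{Hol}$-invariant hermitian metric $g'$ on $T_x$, and a $g'$-unitary frame in which $\sigma=R_\bD$.

Let $T_x=\bigoplus T_a$ be the local de Rham decomposition of $\omega$. It has no flat factor, as $\Ric(\omega)=-\omega$. Let $\Pi_a$ be the projection onto $T_a$. Evaluating the curvature on the K\"ahler bivector of $T_a$ gives the Ricci endomorphism of that factor, so $\sqrt{-1}\,\Pi_a$ lies in the holonomy algebra. This has two consequences.
\begin{itemize}
\item The irreducible representations $T_a$ are pairwise inequivalent. So $g'=\bigoplus c_a\,\omega|_{T_a}$ for constants $c_a>0$.
\item Each $\Pi_a$ annihilates $\sigma$. So $\sum\sqrt{c_a}\,\Pi_a$ fixes $\sigma$.
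\end{itemize}
This last map takes our $g'$-unitary frame to an $\omega$-unitary frame, in which again $\sigma=R_\bD$.

Work in that frame, and let $\mathfrak k$ be the Lie algebra of $S\cap U(n)$. As $\sigma$ is parallel, the curvature tensor $R$ takes values in $\mathfrak k$. So does $R_\bD$, since $\bD$ is symmetric. Let $\overline R$ be the average of $R$ over $S\cap U(n)$. Then $\overline R-R_\bD$ is a $\mathfrak k$-invariant algebraic curvature tensor with values in $\mathfrak k$. By Cartan's construction it is the curvature tensor of a symmetric space. Its Ricci tensor vanishes, and a Ricci-flat symmetric space is flat. Therefore $\overline R=R_\bD$, and
$$\langle R,R_\bD\rangle=\langle\overline R,R_\bD\rangle=|R_\bD|^2.$$
This is the required identity.
\end{proof}

\subsection{Proofs of the theorems.}

\begin{proof}[Proof of Theorem \ref{symm}]
The two conditions are necessary by Section \ref{BB}. Conversely, assume (1). The Chern-Weil formula on the compact dual of $\bD$ gives
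$$|R_\bD|^2=2n(n-1)\gamma(\bD)-n(n-2).$$
Integrate the identity of Lemma \ref{pyth}. Theorem \ref{energy} and $\int\omega^n=(2\pi)^n\cL^n$ then give \eqref{defect}.

If (2) also holds, then $R=\sigma$. So $R$ is parallel and equals $R_\bD$ in a unitary frame. By Cartan's theorem, $(X^\circ,\omega)$ is locally holomorphically isometric to $\bD$. Proposition \ref{uniform} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
For the ball,
$$R_{\mathbb B^n}(u\otimes v)=-\frac{u\otimes v+v\otimes u}{n+1}.$$
This formula defines a logarithmic tensor on any pair, so condition (1) of Theorem \ref{symm} always holds. Condition (2) is the stated equality, because $\gamma(\mathbb B^n)=\frac n{2(n+1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Conjugation by $\tau$ preserves stable pairs, models, intersection numbers and logarithmic tensors. It remains to see that $R_\bD^\tau$ is linearly equivalent to $R_\bD$.

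Let $\mathfrak p^+\oplus\mathfrak k_{\mathbb C}\oplus\mathfrak p^-$ be the usual decomposition of the complexified Lie algebra of $\Aut(\bD)$, and identify $\mathfrak p^-$ with the dual of $\mathfrak p^+$ by the Killing form. Up to a rational factor, $R_\bD$ is the triple bracket $\mathfrak p^+\otimes\mathfrak p^-\otimes\mathfrak p^+\to\mathfrak p^+$. It therefore has rational coefficients in a Chevalley basis. Now apply Theorem \ref{symm}.
\end{proof}

\section{Isolated log canonical singularities}

We now prove Theorem \ref{local}. The given metric need not extend to a global K\"ahler-Einstein metric, so we use the flow with Dirichlet boundary values.

\begin{proof}[Proof of Theorem \ref{local}]
Realize the germ in a projective variety $X$ which is smooth away from $p$. Let $\pi:Y\to X$ be a log resolution which is an isomorphism away from $p$ and has a relatively anti-ample exceptional divisor $B$. Let $\mu_0$ be the volume form near $p$ defined by a local generator of a multiple of $K_X$. Put $\varphi=\log(\omega^n/\mu_0)$, so that $\omega=\ddbar\varphi$.

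\smallskip\noindent{\bf Step 1: The potential is admissible near $p$.}
For the metrics of \cite[Theorem 1.1]{DFS}, this is part (2) of that theorem. Suppose instead that $\omega$ is complete near $p$. If $\Delta_1$ is a general member of a sufficiently ample linear system, then $(X,\frac12\Delta_1)$ is a stable pair with $\Sigma=\{p\}$. By Theorem \ref{known}, its K\"ahler-Einstein metric is complete near $p$ and has an admissible potential. By \cite[Theorem 1.3]{DFS}, the ratio of the volume forms of two K\"ahler-Einstein metrics that are complete near $p$ tends to $1$ at $p$. Hence $\varphi$ is admissible.

\smallskip\noindent{\bf Step 2: Approximation.}
Take a K\"ahler form on $X$, and compose a local potential having a strict minimum at $p$ with a convex function. This gives a smooth closed form $\theta_0\ge0$ in the same class, which vanishes on a small closed neighborhood $N$ of $p$ and is positive outside $N$. Let $\chi$ be a cut-off function supported in $\cU$ and equal to $1$ near $N$. For large $A$,
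$$\tilde\omega=A\theta_0+\ddbar(\chi\varphi)$$
is a K\"ahler metric on $X\setminus\{p\}$, and it equals $\omega$ on $N$. The measure $\mu=e^{-\chi\varphi}\tilde\omega^n$ equals $\mu_0$ on $N$.

Apply Proposition \ref{approx} on $Y$, with $\theta=A\pi^*\theta_0$ and with $B$ rescaled. By Step 1 and uniqueness, we obtain K\"ahler metrics $\omega_j$ on $Y$ that converge smoothly to $\tilde\omega$ away from $B$. Let $W\subset\pi^{-1}(N)$ be a connected compact neighborhood of $\pi^{-1}(p)$ with smooth boundary. On $W$ we have $\xi=0$ and $\theta=0$. So \eqref{ricci}, \eqref{L1} and \eqref{Kg} give $\int_W|\cK_{g_j}|\omega_j^n\to0$.

\smallskip\noindent{\bf Step 3: The flow with boundary values.}
Run \eqref{flow} on $W$, with $h=g_j$ on $\partial W$. It exists for all time \cite[Section 6]{Si}. As in \cite{Do}, $|\cK_h|$ is a subsolution of the heat equation that vanishes on $\partial W$ for $t>0$, and so it decays exponentially. Thus we can find metrics $h_j=g_j(H_j\cdot,\cdot)$ on $W$ with $\sup|\cK_{h_j}|\le1/j$.

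By Lemma \ref{compare}, $H_j\to\Id$ locally uniformly in the interior of $W\setminus\pi^{-1}(p)$. Since $\cK_{h_j}$ is bounded, the interior estimates of \cite[Proposition 1]{BS} (see also \cite[Lemma 6.4]{Si}) bound $H_j$ in $C^1_{loc}$ and $W^{2,2}_{loc}$ there.

Let $\zeta$ be a cut-off function supported in the interior of $W$ and equal to $1$ on a neighborhood $W'$ of $\pi^{-1}(p)$. Define a metric on $T_Y\oplus\mathcal O$ over all of $Y$ by
$$\tilde h_j=g_j\big(\exp(\zeta\log H_j)\cdot,\cdot\big).$$
Then $\cK_{\tilde h_j}$ is bounded in $L^2(Y,\omega_j)$. Indeed, it tends to zero uniformly on $W'$, and outside $W'$ we have the bounds above and the smooth convergence of $\omega_j$. The classes $[\omega_j]$ are bounded, so \eqref{CW} bounds $\int_{W'}|G_{h_j}|^2\omega_j^n$ independently of $j$.

By \eqref{lsc}, $|R^\circ(\omega)|^2$ is integrable on $W'\setminus\pi^{-1}(p)$. The volume of this set is at most $\lim\int_Y\omega_j^n<\infty$, so $|R|^2$ is integrable as well.
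\end{proof}

\begin{thebibliography}{99}

\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{A} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem{BB} W. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).

\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994.

\bibitem{BG} R. Berman and H. Guenancia, \emph{K\"ahler-Einstein metrics on stable varieties and log canonical pairs}, Geom. Funct. Anal. 24 (2014).

\bibitem{Br} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).

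\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Ca} B. Cadorel, \emph{Uniformization of varieties with log-canonical singularities}, preprint.

\bibitem{CD} F. Catanese and A. Di Scala, \emph{A characterization of varieties whose universal cover is a bounded symmetric domain without ball factors}, Adv. Math. 257 (2014).

\bibitem{CCHSTT} Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o and F. Tong, \emph{On K\"ahler-Einstein currents}, arXiv:2502.09825.

\bibitem{CGG} B. Claudon, P. Graf and H. Guenancia, \emph{Equality in the Miyaoka-Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. 362 (2024).

\bibitem{DFS} V. Datar, X. Fu and J. Song, \emph{K\"ahler-Einstein metrics near an isolated log-canonical singularity}, J. Reine Angew. Math. 797 (2023), arXiv:2106.05486.

\bibitem{De} Y. Deng, \emph{A characterization of complex quasi-projective manifolds uniformized by unit balls}, with an appendix with B. Cadorel, Math. Ann. 384 (2022).

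\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Do} S. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992).

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem{FHJ} X. Fu, H.-J. Hein and X. Jiang, \emph{Asymptotics of K\"ahler-Einstein metrics on complex hyperbolic cusps}, arXiv:2108.13390.

\bibitem{FS} X. Fu and J. Song, \emph{Twisted K\"ahler-Einstein metrics and orbifold fundamental groups for log canonical pairs}, arXiv:2612.04996.

\bibitem{GP} P. Graf and A. Patel, \emph{Uniformization of klt pairs by bounded symmetric domains}, preprint.

\bibitem{GGK} D. Greb, H. Guenancia and S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).

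\bibitem{GKPT1} D. Greb, S. Kebekus, T. Peternell and B. Taji, \emph{The Miyaoka-Yau inequality and uniformisation of canonical models}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{GKPT2} D. Greb, S. Kebekus, T. Peternell and B. Taji, \emph{Harmonic metrics on Higgs sheaves and uniformization of varieties of general type}, Math. Ann. 378 (2020).

\bibitem{Gu} H. Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. 3 (2016).

\bibitem{GT} H. Guenancia and B. Taji, \emph{Orbifold stability and Miyaoka-Yau inequality for minimal pairs}, Geom. Topol. 26 (2022).

\bibitem{Kaz} D. Kazhdan, \emph{On arithmetic varieties II}, Israel J. Math. 44 (1983).

\bibitem{Kob} R. Kobayashi, \emph{Einstein-K\"ahler $V$-metrics on open Satake $V$-surfaces with isolated quotient singularities}, Math. Ann. 272 (1985).

\bibitem{Kob2} R. Kobayashi, \emph{Uniformization of complex surfaces}, Adv. Stud. Pure Math. 18-II (1990).

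\bibitem{KNS} R. Kobayashi, S. Nakamura and F. Sakai, \emph{A numerical characterization of ball quotients for normal surfaces with branch loci}, Proc. Japan Acad. Ser. A 65 (1989).

\bibitem{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem{Kr} A. Kresch, \emph{On the geometry of Deligne-Mumford stacks}, Proc. Sympos. Pure Math. 80, Part 1 (2009).

\bibitem{LT} C. Li and G. Tian, \emph{Orbifold regularity of weak K\"ahler-Einstein metrics}, Contemp. Math. 735 (2019).

\bibitem{Mok} N. Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, Progr. Math. 296 (2012).

\bibitem{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem{Si} C. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

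\bibitem{So} J. Song, \emph{Degeneration of K\"ahler-Einstein manifolds of negative scalar curvature}, arXiv:1706.01518.

\bibitem{TY} G. Tian and S.-T. Yau, \emph{Existence of K\"ahler-Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in Mathematical aspects of string theory, World Scientific, 1987.

\bibitem{Ts} H. Tsuji, \emph{A characterization of ball quotients with smooth boundary}, Duke Math. J. 57 (1988).

\bibitem{VZ} E. Viehweg and K. Zuo, \emph{Arakelov inequalities and the uniformization of certain rigid Shimura varieties}, J. Differential Geom. 77 (2007).

\bibitem{Y0} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977).

\bibitem{Y1} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

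\bibitem{Y2} S.-T. Yau, \emph{A splitting theorem and an algebraic geometric characterization of locally Hermitian symmetric spaces}, Comm. Anal. Geom. 1 (1993).

\end{thebibliography}

\end{document}
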